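\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\qedsymbol}{$\blacksquare$}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}

\title{Bicolored trees and the coefficients of Speyer's invariant of a matroid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $g_M(t)$ be Speyer's matroid invariant, which comes from the $K$-classes of torus orbit closures in the Grassmannian. We solve, for every matroid, the problem of finding objects that its coefficients count. They consist of two bases and a bicolored tree, subject to conditions that can be read from the fundamental graphs of the bases. It follows that $(g_M(t)-t)/(1+t)$ has nonnegative coefficients for every connected matroid with at least two elements. This strengthens Speyer's positivity and $f$-vector conjectures, which were recently proved by Wang. Our argument is independent of that proof.
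\end{abstract}

\section{Introduction}

This article is concerned with finding a combinatorial interpretation of Speyer's invariant $g_M(t)=\sum_i g_i(M)t^i$. If $M$ is a matroid on $n$ elements with $c(M)$ connected components and with no loops or coloops, then
\begin{equation}\label{eq:intro}
g_M(t)=(-1)^{c(M)}\,\chi\big(X_n,\ \lambda_{-1-t}(\mathcal S_M)\,\lambda_{-1}(\mathcal Q_M^\vee)\big).
\end{equation}
Here $X_n$ is the permutohedral variety, $\mathcal S_M$ and $\mathcal Q_M$ are the tautological $K$-classes of $M$, and $\lambda_s=\sum_k s^k\bigwedge^k$. One sets $g_M=0$ if $M$ has a loop or a coloop. Section~\ref{sec:speyer} rewrites \eqref{eq:intro} as an explicit sum over permutations.

Speyer \cite{Sp2} defined $g_M$ from a torus orbit closure in the Grassmannian, and proved by Kawamata--Viehweg vanishing that its coefficients are nonnegative when $M$ is realizable in characteristic zero. Fink and Speyer \cite{FS} treated arbitrary matroids, and the form \eqref{eq:intro} uses \cite{BEST}. Nonnegativity for all matroids was conjectured by Speyer, and it implies his $f$-vector conjecture for matroid subdivisions \cite{Sp1}. It was established for sparse paving, paving and split matroids \cite{FeS,W2,GX}, and for the coefficient of $t^{\operatorname{rk}M}$ \cite{BF,EFL}, which had been singled out in \cite{FSS}.

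The general case was recently proved by Wang \cite{W3}, who expresses $g_i(M)$ as a sum of dimensions of homology groups by means of a vanishing theorem resting on the Hodge--Riemann relations. He attributes the main idea of the non-realizable case to a machine-generated argument obtained by Ferroni. He also reports a proof announced by Gupta, which we have not seen.

Less is known about what the coefficients count. The first one is Crapo's beta invariant, which counts bases with prescribed activities \cite{Cr}. For Schubert matroids, Ferroni \cite{Fe} showed that all the coefficients count Delannoy paths. For truncations and free extensions, Xie, Zhang and Zhong \cite{XZZ} compute them by a recurrence with nonnegative terms. For an arbitrary matroid, the formulas known to us are alternating sums or dimensions of homology groups.

\subsection{Statement of results}

Since $g_M$ is multiplicative under direct sums, it is enough to consider connected matroids with at least two elements. For these, Theorem~\ref{thm:main} gives the cancellation-free formula
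\[
g_M(t)=\sum_{(B,\Gamma,B')}t^{\kappa(\Gamma)}(1+t)^{\#(B'\setminus B)}.
\]
Here $B$ and $B'$ are bases of $M$, and $\Gamma$ is a tree whose edges are the elements of $M$ and whose vertices are colored black and white, $\kappa(\Gamma)$ of them black. The triples that occur are specified in Definitions~\ref{def:tree} and~\ref{def:companion}. They can be recognized in polynomial time, so the coefficients of $g_M$ belong to the class $\#\mathsf P$ (Corollary~\ref{cor:count}).

In Theorem~\ref{thm:morse} we deduce that
\[
g_k(M)-g_{k-1}(M)+\cdots+(-1)^{k-1}g_1(M)+(-1)^k\ \geq\ 0\qquad\text{for all }k\geq1.
\]
Adding two consecutive inequalities recovers $g_k(M)\geq 0$. Corollary~\ref{cor:fvector} is the corresponding strengthening of the $f$-vector conjecture. The proofs use no vanishing theorem and no Hodge theory.

\subsection{Organization of the article}

Section~\ref{sec:prelim} collects what we need about matroids, Speyer's invariant and lexicographic vectors.

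In Section~\ref{sec:lattice} we sort the interior lattice points of a Minkowski sum into half-open cells of a mixed subdivision. Perturbing lattice points to make cells half-open is a standard device \cite{KV}. The subdivision is the one behind the fan displacement rule \cite{FuS}, which has been used for $K$-classes of matroids in \cite{BF,W1}. Trees of the kind that index our cells also describe tropical critical points in \cite{AEP}. The step particular to this article is to let the direction of the perturbation depend on the lattice point.

In Section~\ref{sec:formula} we evaluate the contribution of each cell by deletion and contraction, in the manner of \cite[Section 4]{BEST}, and obtain the formula. Section~\ref{sec:link} contains the inequalities.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Conventions.} Throughout, $E=\{1,\ldots,n\}$ with $n\geq2$. For $A\subset E$ we write $\e_A\in\R^E$ for its indicator vector, and $x(A)=\sum_{a\in A}x_a$ for $x\in\R^E$. The level sets of $x$ are always listed by decreasing value of $x$. If $P$ is a polytope, $P_x$ is the face on which $\langle x,\cdot\rangle$ is maximal. Interiors are relative interiors. The phrase ``for small $\eps$'' means for all sufficiently small $\eps\geq0$.

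A \textbf{root} is a vector $\e_a-\e_b$. A subspace spanned by roots consists of the vectors that sum to zero on each block of some partition of $E$. A vector $m$ with $m(E)=0$ is \textbf{generic} if $m(A)\neq0$ for every nonempty proper subset $A$. The only subspace spanned by roots that contains a generic vector is the whole hyperplane $x(E)=0$.

\subsection{Matroids}

Let $M$ be a matroid on $E$, and let $P(M)$ be the convex hull of the vectors $\e_B$ of its bases. The \textbf{fundamental graph} $G_B$ of a basis $B$ is the bipartite graph on $E$ in which $b\in B$ is adjacent to $a\notin B$ when $(B\setminus b)\cup a$ is a basis. We say that $B$ is \textbf{$x$-maximal} if $\e_B\in P(M)_x$. We use the following standard facts \cite{GGMS,Ox}.

\begin{enumerate}
\item[(M1)] The edges of $P(M)$ are parallel to roots. Its tangent cone $C_B$ at $\e_B$ is generated by the vectors $\e_a-\e_b$, where $b\in B$ and $a\notin B$ are adjacent in $G_B$.
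\item[(M2)] If $M$ is connected, then every $G_B$ is connected and $\dim P(M)=n-1$.
\item[(M3)] Let $x$ have level sets $E_1,\ldots,E_c$, and let $M_j$ be obtained by restricting $M$ to $E_1\cup\cdots\cup E_j$ and contracting $E_1\cup\cdots\cup E_{j-1}$. The $x$-maximal bases $B$ are the unions of one basis from each $M_j$. The fundamental graph of $B\cap E_j$ in $M_j$ is the induced subgraph $G_B[E_j]$.
\item[(M4)] Removing the vertex $e$ from $G_B$ gives the fundamental graph of $B\setminus e$ in $M/e$ if $e\in B$, and that of $B$ in $M\setminus e$ if $e\notin B$. The isolated vertices of $G_B$ are the loops and coloops of $M$.
\end{enumerate}

\begin{definition}
A linear order on the vertices of a graph is \textbf{connected} if every vertex except the first has an earlier neighbor.
\end{definition}

Every connected graph has such an order. If the vertex set is $E$, the \textbf{standard} one begins with $1$ and repeatedly appends the smallest new vertex adjacent to one already listed.

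\begin{remark}
Fix a linear order on $E$. The bases $B$ that contain the first element, and for which the order is connected for $G_B$, are those of internal activity $1$ and external activity $0$. Their number is the beta invariant \cite{Cr}.
\end{remark}

\subsection{Permutohedra and Speyer's invariant}\label{sec:speyer}

Write $y=1+t$, and $T^v=\prod_aT_a^{v_a}$ for $v\in\Z^E$. Let $\mathcal K$ be the ring of tuples $\xi=(\xi_\pi)$ of elements of $\Z[y][T_1^{\pm1},\ldots,T_n^{\pm1}]$, indexed by the permutations $\pi=(\pi_1,\ldots,\pi_n)$ of $E$, with the following property: $T_a-T_b$ divides $\xi_\pi-\xi_{\pi'}$ whenever $\pi$ and $\pi'$ differ by exchanging two consecutive entries $a,b$.

By \cite[Section 6]{VV} (see also \cite[Section 2]{BEST}), $\mathcal K$ is the equivariant $K$-ring of $X_n$ with the variable $y$ adjoined, and it is spanned over $\Z[y]$ by equivariant line bundles. The equivariant Euler characteristic is the Laurent polynomial
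\[
\chi^T(\xi)=\sum_\pi\xi_\pi\prod_{i=1}^{n-1}\frac{T_{\pi_i}}{T_{\pi_i}-T_{\pi_{i+1}}}.
\]

Let $Q\subset\R^E$ be a lattice polytope whose edges are parallel to roots. For each $\pi$ it has a vertex $q_\pi$ that maximizes all $x$ with $x_{\pi_1}>\cdots>x_{\pi_n}$. We put $L_Q=(T^{-q_\pi})_\pi\in\mathcal K$, so that $L_{P+Q}=L_PL_Q$. We call $Q$ a \textbf{permutohedron} if the $n!$ vertices $q_\pi$ are distinct. The classes $L_Q$ of permutohedra are the duals of the ample equivariant line bundles.

\begin{lemma}\label{lem:span}
The classes $L_Q$ of permutohedra span $\mathcal K$ over $\Z[y]$.
\end{lemma}

\begin{proof}
Fix a permutohedron $Q$. We have $\prod_\pi(1-T^{q_\pi}L_Q)=0$, since each entry of this tuple has a vanishing factor. Hence $1=L_QR(L_Q)$ for a polynomial $R$ with coefficients in $\Z[T_1^{\pm1},\ldots,T_n^{\pm1}]$. Any equivariant line bundle $L$ therefore equals $LL_Q^kR(L_Q)^k$. For large $k$, this is an integer combination of duals of ample line bundles.
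\end{proof}

Let $B_\pi(M)$ be the basis that the greedy algorithm selects when it reads the elements in the order $\pi$. Define $\phi^M\in\mathcal K$ by
\[
\phi^M_\pi=\prod_{b\in B_\pi(M)}(T_b-y)\prod_{a\notin B_\pi(M)}(1-T_a).
\]
At $\pi$, the classes $\mathcal S_M$ and $\mathcal Q_M^\vee$ are $\sum_{b\in B_\pi(M)}T_b^{-1}$ and $\sum_{a\notin B_\pi(M)}T_a$. Formula \eqref{eq:intro}, which is \cite[Theorem 6.5]{FS} combined with \cite[Section 10.5]{BEST}, thus reads
\begin{equation}\label{eq:g}
(-1)^{c(M)}g_M(t)=\chi^T\big(L_{P(M)}\,\phi^M\big)\Big|_{T_1=\cdots=T_n=1}.
\end{equation}

\subsection{Lexicographic vectors}

\begin{definition}
Let $S$ be a nonempty finite linearly ordered set. A vector $m\in\Z^S$ is \textbf{lexicographic} if $m(S)=0$ and, for every nonempty $A\subset S$ avoiding the first element, $m(A)$ is nonzero and has the sign of $m_{\min A}$.
\end{definition}

Such a vector is generic. If $\#S\geq2$, its first two entries have opposite signs.

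\begin{lemma}\label{lem:merge}
Let $m\in\Z^S$ be lexicographic, and let $(S_i)_{i\in I}$ be a partition of $S$. Order $I$ according to the elements $\min S_i$. Then $(m(S_i))_{i\in I}$ is lexicographic.
\end{lemma}

\begin{proof}
Let $J\subset I$ be nonempty and avoid the first index. The sets $\bigcup_{i\in J}S_i$ and $S_{\min J}$ avoid the first element of $S$ and have the same minimum. So the sums of $m$ over them are nonzero and have the same sign.
\end{proof}

\begin{lemma}\label{lem:cone}
Let $G$ be a bipartite graph on $S$ with sides $B$ and $S\setminus B$. Let $C(G)$ be the cone generated by the vectors $\e_a-\e_b$ with $b\in B$ adjacent to $a$. A lexicographic vector $f$ lies in $C(G)$ if and only if the order of $S$ is connected for $G$ and every element $a$ other than the first satisfies
\[
f_a<0\iff a\in B.
\]
\end{lemma}

\begin{proof}
Suppose that $f\in C(G)$. The condition on signs is immediate. Assume that an element $a$ other than the first has no earlier neighbor, and let $A$ consist of $a$ and its neighbors. Then $f(A)$ has the sign of $f_a$. If $a\notin B$, then $f_a>0$ while every generator of $C(G)$ has sum at most $0$ on $A$, a contradiction. The case $a\in B$ is symmetric.

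For the converse we use induction on $\#S$. If $\#S=1$ then $f=0$. Otherwise let $a$ be the last element and $a'$ a neighbor of it. The sign condition gives $f_a(\e_a-\e_{a'})\in C(G)$. Subtracting this vector from $f$ merges $a$ into $a'$. By Lemma~\ref{lem:merge} the result is lexicographic on $S\setminus a$, and its entries after the first keep their signs. It lies in $C(G)$ by induction.
\end{proof}

\section{On the interior lattice points of a Minkowski sum}\label{sec:lattice}

From now on $M$ is a connected matroid on $E$, and $P=P(M)$. We make two choices:
\begin{enumerate}
\item a vector $w\in\R^E$ whose $2^n$ subset sums are distinct;
\item for each basis $B$, a connected order $<_B$ of the graph $G_B$.
\end{enumerate}
The \textbf{standard choices} are $w_a=2^{-a}$ and the standard orders.

If $a_0<_B\cdots<_Ba_{n-1}$ are the elements of $E$, define $m^B\in\Z^E$ by $m^B(E)=0$ and, for $i\geq1$,
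\[
m^B_{a_i}=\begin{cases}-2^{\,n-1-i}&\text{if }a_i\in B,\\ \phantom{-}2^{\,n-1-i}&\text{if }a_i\notin B.\end{cases}
\]
This vector is lexicographic for $<_B$, and it lies in $C_B$ by Lemma~\ref{lem:cone}. It is generic, and the faces of $C_B$ are generated by roots. Therefore $m^B$ lies in the interior of $C_B$.

\subsection{Bicolored trees}

A \textbf{bicolored tree} is a tree $\Gamma$ with edge set $E$ and unlabelled vertices, colored so that each edge has one black end and one white end. Let $E_u$ be the set of edges at a vertex $u$. The tree is determined by the two partitions $\{E_u:u\text{ black}\}$ and $\{E_u:u\text{ white}\}$ of $E$. We write $\kappa(\Gamma)$ for the number of black vertices.

Assign real heights to the vertices so that the height of the white end of each edge $a$, minus that of its black end, is $w_a$. This determines the heights up to a common constant, which plays no role. Distinct vertices have distinct heights, by the choice of $w$. Let $x^\bullet_a$ and $x^\circ_a$ be the heights of the black and white ends of $a$. Then $x^\circ=x^\bullet+w$, and the two partitions above are the partitions into level sets of $x^\bullet$ and of $x^\circ$.

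For $a\in E_u$, the \textbf{branch} $S(u,a)$ consists of $a$ and all edges reached from $u$ through $a$. The branches at $u$ partition $E$. Given a basis $B$, the \textbf{local order} on $E_u$ sorts the edges $a$ according to the elements $\min S(u,a)$, where minima and comparisons refer to $<_B$.

\begin{definition}\label{def:tree}
Let $B$ be a basis. A bicolored tree is a \textbf{$B$-tree} if
\begin{enumerate}
\item[(T1)] $B$ is $x^\circ$-maximal;
\item[(T2)] at each white vertex $u$, the local order is connected for $G_B[E_u]$;
\item[(T3)] at each white vertex $u$, and for each $a\in E_u$ other than the first, exactly one of the statements $a\in B$ and $\min S(u,a)\in B$ holds.
\end{enumerate}
\end{definition}

For any basis $B$ and any bicolored tree $\Gamma$, define $\nu,f\in\Z^E$ as follows. If $a$ has black end $u$ and white end $u'$, put
\[
\nu_a=m^B(S(u,a)),\qquad f_a=-m^B(S(u',a)).
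\]
These two branches cover $E$ and have only $a$ in common, so
\begin{equation}\label{eq:nu}
\nu=m^B+f.
\end{equation}
By Lemma~\ref{lem:merge}, the restriction of $\nu$ to $E_u$ is lexicographic for the local order at each black vertex $u$. The same holds for $f$ at each white vertex.

\begin{lemma}\label{lem:tree}
The tree $\Gamma$ is a $B$-tree if and only if $\e_B+\eps f\in P_{x^\circ}$ for small $\eps$. In that case $\nu$ lies in the interior of $C_B$. In particular $\nu_a<0$ for $a\in B$ and $\nu_a>0$ for $a\notin B$.
\end{lemma}

\begin{proof}
Condition (T1) says that $\e_B\in P_{x^\circ}$. When it holds, (M1) shows that the tangent cone of $P_{x^\circ}$ at $\e_B$ is the product of the cones $C(G_B[E_u])$ over the white vertices $u$. For an edge $a$ other than the first at $u$, we have $f_a<0$ exactly when $\min S(u,a)\notin B$. By Lemma~\ref{lem:cone}, conditions (T2) and (T3) therefore say that $f$ lies in this tangent cone.

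In that case $f\in C_B$. As $m^B$ is interior to $C_B$, so is $\nu$ by \eqref{eq:nu}. On $C_B$ each coordinate has a constant weak sign and is not identically zero, so that sign is strict in the interior.
\end{proof}

\subsection{A bijection}

\begin{proposition}\label{prop:bijection}
Let $Q$ be a permutohedron. Consider the triples $(B,\Gamma,q)$ in which $B$ is a basis, $\Gamma$ is a $B$-tree, and $q\in\Z^E$ satisfies $q-\eps\nu\in Q_{x^\bullet}$ for small $\eps$. The map $(B,\Gamma,q)\mapsto\e_B+q$ is a bijection from these triples onto the interior lattice points of $P+Q$.
\end{proposition}

\begin{proof}
\emph{Step 1: forests.} For $x\in\R^E$, let $V(x)$ be the space of vectors that sum to zero on each level set of $x$. It contains the direction spaces of $P_x$ and $Q_x$.

Let $\Gamma(x)$ be the bipartite multigraph with a black vertex for each level set of $x$ and a white vertex for each level set of $x+w$, in which $a\in E$ joins the two level sets containing it. The alternating sum of $w$ along a cycle would vanish, so $\Gamma(x)$ is a forest.

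Let $v\in V(x+w)$ and $v'\in V(x)$. If $v+v'=0$, then $v$ sums to zero at every vertex of this forest, and removing leaves one at a time gives $v=0$. If $v+v'$ is integral, then $v$ has an integer sum at every vertex, and the same argument shows that $v$ and $v'$ are integral.

\emph{Step 2: decomposing a point.} Call a pair $(p,q)$ \textbf{aligned} if it lies in $P_{x+w}\times Q_x$ for some $x$. Equivalently, it maximizes $\langle w,p\rangle+\langle x,p+q\rangle$ on $P\times Q$. We claim that each $z\in P+Q$ is the sum of exactly one aligned pair.

By linear programming duality, the aligned pairs with sum $z$ are the pairs in $P\times Q$ that maximize $\langle w,p\rangle$ subject to $p+q=z$. So one exists, say $(p,q)\in P_{x+w}\times Q_x$. Another such pair $(p',q')$ gives the same value of $\langle w,p\rangle+\langle x,p+q\rangle$, and hence lies in the same product of faces. Step~1 applied to $p-p'$ and $q-q'$ proves the claim.

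If $z$ is integral, subtract from $p$ and $q$ a vertex of each of the two faces. Step~1 then shows that $p$ and $q$ are integral. Thus $p=\e_B$ for a basis $B$.

\emph{Step 3: detecting the interior.} Let $z=\e_B+q$ be a lattice point of $P+Q$, written as the sum of its aligned pair. Then
\begin{equation}\label{eq:interior}
z\text{ is interior to }P+Q\iff z-\eps m^B\in P+Q\text{ for small }\eps.
\end{equation}
The forward implication holds because $P+Q$ has dimension $n-1$. If $z$ is on the boundary, some nonconstant $x$ is maximized on $P+Q$ at $z$, and therefore on $P$ at $\e_B$. Since $m^B$ is interior to $C_B$, we get $\langle x,m^B\rangle<0$. So $z-\eps m^B\notin P+Q$ for $\eps>0$.

\emph{Step 4: the map is well defined and injective.} Take a triple $(B,\Gamma,q)$ and put $z=\e_B+q$. By Lemma~\ref{lem:tree} and \eqref{eq:nu}, for small $\eps$ the pair
\begin{equation}\label{eq:pair}
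(\e_B+\eps f,\ q-\eps\nu)
\end{equation}
is aligned and has sum $z-\eps m^B$. So $z$ is interior by \eqref{eq:interior}. By Step~2, $z$ determines $B$ and $q$, and then also $f$ and $\nu$.

Let $U$ and $U'$ be the direction spaces of the smallest faces of $P$ and $Q$ that contain the two points \eqref{eq:pair} for small $\eps$. These spaces are determined by $z$ and are spanned by roots. Their sum contains the generic vector $m^B=\nu-f$, so it has dimension $n-1$. But $U\subset V(x^\circ)$ and $U'\subset V(x^\bullet)$, and the sum of the two larger spaces is direct by Step~1. Both inclusions are therefore equalities. Hence $z$ determines the two partitions of $E$, and with them $\Gamma$.

\emph{Step 5: the map is surjective.} Let $z$ be an interior lattice point, with aligned pair $(\e_B,q)$. The polytopes $P_{x+w}+Q_x$ are finite in number and cover $P+Q$. So one of them contains $z-\eps m^B$ for small $\eps$, and for this $x$ we have $m^B\in V(x+w)+V(x)$.

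It follows that $m^B$ sums to zero on the edges of each component of $\Gamma(x)$. As $m^B$ is generic, $\Gamma=\Gamma(x)$ is a tree, and we may take $x^\bullet=x$. Its vectors $f$ and $\nu$ lie in $V(x+w)$ and $V(x)$ respectively. The aligned pair of $z-\eps m^B$ lies in $P_{x+w}\times Q_x$ for small $\eps$, including $\eps=0$. By Step~1 and \eqref{eq:nu} it must be \eqref{eq:pair}. Lemma~\ref{lem:tree} now shows that $(B,\Gamma,q)$ is one of our triples.
\end{proof}

\subsection{From lattice points to Euler characteristics}

Let $\pi=(\pi_1,\ldots,\pi_k)$ be a permutation of a subset of $E$ on which a vector $\nu$ is defined. Put
\[
\Omega_\nu(\pi)=\prod_{i=1}^{k-1}\frac{s_i}{T_{\pi_i}-T_{\pi_{i+1}}},\qquad
s_i=\begin{cases}T_{\pi_{i+1}}&\text{if }\nu_{\pi_1}+\cdots+\nu_{\pi_i}>0,\\ T_{\pi_i}&\text{otherwise.}\end{cases}
\]
Let $\Gamma$ be a $B$-tree, and let $E_1,\ldots,E_\kappa$ be the level sets of $x^\bullet$. For $\xi\in\mathcal K$ define
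\[
\chi_{B,\Gamma}(\xi)=\sum_{\pi^1,\ldots,\pi^\kappa}\xi_{\pi^1\cdots\pi^\kappa}\prod_{j=1}^\kappa\Omega_\nu(\pi^j),
\]
where $\pi^j$ runs over the permutations of $E_j$ and $\pi^1\cdots\pi^\kappa$ is their concatenation.

\begin{proposition}\label{prop:euler}
For every $\xi\in\mathcal K$,
\[
\chi^T(L_P\,\xi)=\sum_{B}\ \sum_{\Gamma\text{ a $B$-tree}}(-1)^{\kappa(\Gamma)-1}\,T^{-\e_B}\,\chi_{B,\Gamma}(\xi).
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:span} we may assume that $\xi=L_Q$ for a permutohedron $Q$. We use Brion's theorem \cite{Br,BHS}: the generating function of the lattice points of a rational polytope is the sum of the rational generating functions of the lattice points of its vertex cones.

Apply it to $Q_{x^\bullet}+\eps\nu$, with $\eps>0$ small and rational. The vertices are $q_\pi+\eps\nu$ for $\pi=\pi^1\cdots\pi^\kappa$. The lattice points of the cone at such a vertex are
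\[
q_\pi+\sum_ik_i(\e_{\pi_{i+1}}-\e_{\pi_i}),\qquad k_i\in\Z,\quad k_i\geq-\eps(\nu_{\pi_1}+\cdots+\nu_{\pi_i}),
\]
where $i$ runs over the $n-\kappa$ indices with $\pi_i$ and $\pi_{i+1}$ in the same level set. These partial sums of $\nu$ are nonzero. The condition is $k_i\geq0$ when the partial sum is positive and $k_i\geq1$ when it is negative. In both cases the sum of $(T_{\pi_i}/T_{\pi_{i+1}})^{k_i}$ is $-s_i/(T_{\pi_i}-T_{\pi_{i+1}})$. Hence
\[
\chi_{B,\Gamma}(L_Q)=(-1)^{n-\kappa(\Gamma)}\sum_{q\in\Z^E:\ q-\eps\nu\in Q_{x^\bullet}}T^{-q}.
\]

Now shrink the permutohedron $P+Q$ slightly towards a rational interior point. The same computation, with every $k_i\geq1$, gives $\chi^T(L_PL_Q)=(-1)^{n-1}\sum_zT^{-z}$, where $z$ runs over the interior lattice points of $P+Q$. Proposition~\ref{prop:bijection} finishes the proof.
\end{proof}

\section{The polynomial $g_M(t)$ through trees}\label{sec:formula}

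We now apply Proposition~\ref{prop:euler} to $\xi=\phi^M$. Each term will factor over the black vertices, so we begin with one factor.

\subsection{The contribution of a black vertex}

\begin{proposition}\label{prop:vertex}
Let $N$ be a matroid on a linearly ordered set $S$ with $\#S\geq2$. Let $\nu\in\Z^S$ be lexicographic, and put $D=\{a\in S:\nu_a<0\}$. Then $\sum_\pi\phi^N_\pi\,\Omega_\nu(\pi)$, summed over the permutations of $S$, is a polynomial. When every $T_a$ is set to $1$ it becomes
\[
(1-y)\sum_{B'}y^{\#(B'\setminus D)}.
\]
The last sum is over the bases $B'$ of $N$ such that the order of $S$ is connected for $G_{B'}$ and the first element of $S$ lies in both or in neither of $B'$ and $D$.
\end{proposition}

\begin{proof}
We use induction on $\#S$ and the identity
\begin{equation}\label{eq:two}
(T_a-y)(1-T_b)-(T_b-y)(1-T_a)=(1-y)(T_a-T_b).
\end{equation}
Suppose that $S=\{a,b\}$ with $D=\{a\}$. The sum over permutations is $T_a(\phi^N_{ab}-\phi^N_{ba})/(T_a-T_b)$. If $N=U_{1,2}$, this equals $T_a(1-y)$, and the only basis to be counted is $D$. Otherwise $N$ has a single basis, whose fundamental graph has no edge, and both sides vanish.

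Now let $\#S=k+1\geq3$, let $e$ be the last element, and put $S'=S\setminus e$. Let $\nu'$ be the lexicographic vector on $S'$ obtained by merging $e$ into the first element. If $A\setminus e$ is a nonempty proper subset of $S'$, then $\nu(A)$ and $\nu'(A\setminus e)$ have the same sign. This follows from the definition when $A$ avoids the first element, and by taking complements otherwise. In particular $\nu'$ is negative exactly on $D\setminus e$.

Fix a permutation $\pi$ of $S'$. For $0\leq i\leq k$, let $\pi^{(i)}$ be obtained by inserting $e$ after the first $i$ entries. Put $\rho_0=\rho_{k+1}=0$ and, for $1\leq i\leq k$,
\[
\rho_i=\frac{T_{\pi_i}}{T_{\pi_i}-T_e}\quad\text{if }\nu_e>0,\qquad
\rho_i=\frac{T_e}{T_{\pi_i}-T_e}\quad\text{if }\nu_e<0.
\]
Then
\begin{equation}\label{eq:insert}
\Omega_\nu(\pi^{(i)})=(\rho_i-\rho_{i+1})\,\Omega_{\nu'}(\pi).
\end{equation}
Indeed, for $i=0$ and $i=k$ there is one new factor, equal to $-\rho_1$ and $\rho_k$ respectively. For $0<i<k$, one factor is replaced by two whose partial sums have the same sign as before. The quotient is then
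\[
\frac{T_e(T_{\pi_i}-T_{\pi_{i+1}})}{(T_{\pi_i}-T_e)(T_e-T_{\pi_{i+1}})}=\rho_i-\rho_{i+1}.
\]

If $e$ is a loop or a coloop, then $\phi^N_{\pi^{(i)}}$ does not depend on $i$, and the sum over $i$ telescopes to zero. No basis is counted either, since $e$ is isolated in every fundamental graph.

Otherwise let $j$ be the least index such that $\pi_1,\ldots,\pi_j$ span $e$, and put $b=\pi_j$ and $I=B_\pi(N/e)$. Adding $e$ to $\{\pi_1,\ldots,\pi_i\}$ raises the rank exactly when $i<j$. Hence $B_\pi(N\setminus e)=I\cup b$, while $B_{\pi^{(i)}}(N)$ is $I\cup e$ for $i<j$ and $I\cup b$ for $i\geq j$. Write
\[
\phi_\pi^{N\setminus e}=\psi\,(T_b-y),\qquad\phi_\pi^{N/e}=\psi\,(1-T_b).
\]
By \eqref{eq:insert} and \eqref{eq:two},
\[
\frac{1}{\Omega_{\nu'}(\pi)}\sum_{i=0}^k\phi^N_{\pi^{(i)}}\,\Omega_\nu(\pi^{(i)})
=\rho_j\,\psi\,(1-y)(T_b-T_e)
=\begin{cases}\phi_\pi^{N\setminus e}+y\,\phi_\pi^{N/e}&\text{if }e\notin D,\\[3pt]
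T_e\big(\phi_\pi^{N\setminus e}+\phi_\pi^{N/e}\big)&\text{if }e\in D.\end{cases}
\]
So our sum is a polynomial. Its value for $N$ is its value for $N\setminus e$ plus its value for $N/e$, the latter multiplied by $y$ if $e\notin D$.

The sum over bases satisfies the same recursion. By (M4), the last element $e$ has a neighbor in every $G_{B'}$, so the order is connected for $G_{B'}$ exactly when it is connected after $e$ is removed.
\end{proof}

\subsection{The formula}

\begin{definition}\label{def:companion}
Let $\Gamma$ be a $B$-tree, with the local orders determined by $<_B$. A basis $B'$ of $M$ is a \textbf{companion} of $(B,\Gamma)$ if
\begin{enumerate}
\item[(C1)] $B'$ is $x^\bullet$-maximal;
\item[(C2)] at each black vertex $u$, the local order is connected for $G_{B'}[E_u]$;
\item[(C3)] the first edge at each black vertex lies in both or in neither of $B$ and $B'$.
\end{enumerate}
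We denote by $\mathcal T(M)$ the set of all such triples $(B,\Gamma,B')$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $M$ be a connected matroid with at least two elements. For every choice of $w$ and of the orders $<_B$,
\[
g_M(t)=\sum_{(B,\Gamma,B')\in\mathcal T(M)}t^{\kappa(\Gamma)}(1+t)^{\#(B'\setminus B)}.
\]
\end{theorem}

\begin{proof}
Let $\Gamma$ be a $B$-tree. Let $E_1,\ldots,E_\kappa$ be the level sets of $x^\bullet$, and let $M_1,\ldots,M_\kappa$ be the minors in (M3). The greedy basis of $M$ for $\pi^1\cdots\pi^\kappa$ is the union of the bases $B_{\pi^j}(M_j)$. Therefore
\[
\chi_{B,\Gamma}(\phi^M)=\prod_{j=1}^\kappa\ \sum_{\pi^j}\phi^{M_j}_{\pi^j}\,\Omega_\nu(\pi^j).
\]
By Lemma~\ref{lem:tree}, $\nu$ has no zero entry and is negative exactly on $B$. Since $\nu(E_j)=0$, each $E_j$ has at least two elements. So Proposition~\ref{prop:vertex} applies to every factor, with $D=B\cap E_j$.

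By (M3), choosing one of the bases counted by each factor amounts to choosing a companion of $(B,\Gamma)$. When every $T_a$ is set to $1$, the product therefore becomes $(-t)^\kappa\sum_{B'}(1+t)^{\#(B'\setminus B)}$, summed over the companions. Substituting this in Proposition~\ref{prop:euler} and using \eqref{eq:g} with $c(M)=1$ gives the formula.
\end{proof}

\begin{corollary}\label{cor:count}
The coefficient $g_i(M)$ is the number of quadruples $(B,\Gamma,B',J)$ with $(B,\Gamma,B')\in\mathcal T(M)$, $J\subset B'\setminus B$ and $\kappa(\Gamma)+\#J=i$. Consequently $(M,i)\mapsto g_i(M)$ is in $\#\mathsf P$ on any class of matroids, connected or not, whose ground sets are given explicitly and in which independence can be tested in polynomial time.
\end{corollary}

\begin{proof}
The first statement follows by expanding the powers of $1+t$. For the second, take the standard choices and encode a tree by its two partitions. The graphs $G_B$ and $G_{B'}$ are found with $O(n^2)$ independence tests. By (M1), a basis $B$ is $x$-maximal exactly when $x_b\geq x_a$ for all adjacent $b\in B$ and $a\notin B$. So all six conditions can be checked on these two graphs in polynomial time.

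For an arbitrary matroid, one first finds the connected components from a fundamental graph. If one of them is a single element, then $g_M=0$. Otherwise one chooses a quadruple for each component.
\end{proof}

There is just one bicolored tree with $\kappa=1$, namely the \textbf{star} with a black center. It has $x^\circ=w$ and $x^\bullet=0$, and conditions (T2) and (T3) are empty for it. So it is a $B$-tree exactly when $B$ is the unique $w$-maximal basis. The local order at its center is $<_B$. Thus the coefficient of $t$ in Theorem~\ref{thm:main} is a count of bases by activities, as in Crapo's formula for the beta invariant.

\begin{example}
Let $M=U_{r,n}$ with $0<r<n$. All fundamental graphs are complete bipartite. The companions of the star are the $r$-sets that agree with $B$ on the first two elements of $<_B$. They contribute
\[
t\sum_p\binom{r-1}{p}\binom{n-r-1}{p}(1+t)^p=\sum_i\frac{(n-i-1)!}{(r-i)!\,(n-r-i)!\,(i-1)!}\,t^i.
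\]
This is already Speyer's value of $g_M(t)$ \cite[Proposition 10.1]{Sp2}, so no other tree occurs in $\mathcal T(M)$.
\end{example}

\begin{example}\label{ex:fano}
Let $M$ be the Fano matroid, with lines $123$, $145$, $167$, $246$, $257$, $347$, $356$, and take the standard choices. The order $<_{124}$ is $1,3,2,5,4,6,7$, and the order $<_{125}$ is $1,3,2,4,5,6,7$. The following triples lie in $\mathcal T(M)$. Each vertex is described by its set of edges, and white leaves are omitted.
\[
\begin{array}{c|c|c|c|c}
B&\text{black vertices}&\text{white vertex}&B'&\text{term}\\ \hline
124&1234567& &124&t\\
124&1234567& &126&t(1+t)\\
124&1234567& &127&t(1+t)\\
124&167,\ 2345&46&147&t^2(1+t)\\
124&257,\ 1346&45&127&t^2(1+t)\\
125&356,\ 1247&45&156&t^2(1+t)
\end{array}
\]
The terms add up to $3t+5t^2+3t^3$. This agrees with the value obtained from $g_{U_{3,7}}=10t+12t^2+3t^3$ by subtracting $t+t^2$ for each of the seven circuit-hyperplanes \cite{FeS}, so the list is complete.
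\end{example}

\section{Link with the $f$-vector conjecture}\label{sec:link}

All but one of the terms in Theorem~\ref{thm:main} are divisible by $1+t$. This gives inequalities stronger than nonnegativity.

\begin{theorem}\label{thm:morse}
If $M$ is connected and has at least two elements, then
\[
g_M(t)=t+t(1+t)\,\widetilde g_M(t)
\]
for a polynomial $\widetilde g_M$ with nonnegative integer coefficients. In particular
\[
g_k(M)-g_{k-1}(M)+\cdots+(-1)^{k-1}g_1(M)+(-1)^k\geq0\qquad\text{for all }k\geq1.
\]
\end{theorem}

\begin{proof}
Suppose that $(B,\Gamma,B)\in\mathcal T(M)$. By (C1), the functional $\langle x^\bullet,\cdot\rangle$ is nonpositive on $C_B$. It vanishes at $\nu$, because $\nu$ sums to zero on each level set of $x^\bullet$. But $\nu$ is interior to $C_B$ by Lemma~\ref{lem:tree}. Hence $x^\bullet$ is constant, $\Gamma$ is the star, and $B$ is the $w$-maximal basis.

Conversely, this triple lies in $\mathcal T(M)$, since $<_B$ is connected for $G_B$. It contributes $t$. Every other triple has $B'\neq B$, and so contributes $t(1+t)$ times a polynomial with nonnegative coefficients. The alternating sum in the statement is the coefficient of $t^{k-1}$ in $\widetilde g_M$.
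\end{proof}

\begin{remark}
One cannot go further and expand $g_M(t)/t$ with nonnegative coefficients in powers of $y=1+t$. In Example~\ref{ex:fano} this expansion is $1-y+3y^2$.
\end{remark}

A \textbf{matroid subdivision} of $P(M)$ is a polyhedral subdivision whose cells are matroid polytopes. A cell is \textbf{interior} if it is not contained in the boundary of $P(M)$. Speyer's invariant is covaluative \cite{Sp2,FS}: in any such subdivision, $g_M$ is the sum of $g_N$ over the interior cells $P(N)$.

\begin{corollary}\label{cor:fvector}
Let $M$ be a connected matroid on $n\geq2$ elements. Suppose that a matroid subdivision of $P(M)$ has $f_i$ interior cells of dimension $n-i$, and put $\delta_i=g_i(M)-f_i$. Then
\[
\delta_k-\delta_{k-1}+\cdots+(-1)^{k-1}\delta_1\geq0\qquad\text{for all }k\geq1.
\]
For a subdivision of the hypersimplex $P(U_{r,n})$ this holds with
\[
\delta_i=\frac{(n-i-1)!}{(r-i)!\,(n-r-i)!\,(i-1)!}-f_i,
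\]
where the fraction is read as $0$ if $i>\min(r,n-r)$.
\end{corollary}

\begin{proof}
Let $P(N)$ be an interior cell of dimension $n-i$. Then $N$ has $i$ connected components. It has no loops or coloops, since otherwise $P(N)$ would lie in a proper face of $P(M)$. Multiplicativity and Theorem~\ref{thm:morse} give $g_N(t)\in t^i+(1+t)\Z_{\geq0}[t]$. Summing over the interior cells, we find that $\sum_i\delta_it^i$ lies in $(1+t)\Z_{\geq0}[t]$. The alternating sums in the statement are the coefficients of its quotient by $1+t$.
\end{proof}

The $f$-vector conjecture of \cite{Sp1} is the assertion $\delta_k\geq0$ for the hypersimplex, which follows by adding two consecutive inequalities. The corollary also relates the deficits in different dimensions. For instance, $\delta_2\geq\delta_1$, and $\delta_{k-1}+\delta_{k+1}\geq\delta_k$ for all $k\geq2$.

We end with two questions that the formula does not answer. The coefficients of $g_M$ are log-concave for truncations and free extensions \cite{XZZ}, and we do not know whether this holds in general. We also do not know whether $g_N\leq g_M$ coefficientwise whenever $N$ and $M$ are connected and $P(N)\subset P(M)$. The maximality conditions (T1) and (C1) need not survive the passage from $N$ to $M$.

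\end{document}
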